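\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Neck}{\mathcal N}
\newcommand{\Cat}{\mathcal C}
\DeclareMathOperator{\tr}{tr}

\title[Least Total Curvature]{The Least Total Curvature of a Minimal Submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant in the gap theorem for complete minimal submanifolds of Euclidean space. In every dimension $n\geq3$ and every codimension, a complete minimal submanifold which is not a plane has total curvature $\int|h|^n$ at least that of the catenoid, and only the catenoid attains this value. More precisely, each end after the first costs at least one catenoid. The result follows from Chern--Lashof inequalities which hold for all proper immersions of finite Willmore energy $\int|h^\circ|^n$, with no hypothesis on the shape of the ends. The same inequalities identify the minimizer of the Willmore energy among proper submanifolds with more than one end, and they give the optimal Li--Yau inequality for this energy.
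\end{abstract}

\maketitle

\section{Introduction}

Let $f:M^n\to\R^N$ be an immersion of a connected manifold, with induced metric $g$, second fundamental form $h$, mean curvature vector $H=\frac1n\tr_gh$ and traceless second fundamental form $h^\circ=h-Hg$. The density $|h^\circ|^nd\mu_g$ is unchanged by conformal maps of the ambient space, and its integral
\[
\W(f):=\int_M|h^\circ|^n\,d\mu_g
\]
is the \emph{Willmore energy} of $f$. If $f$ is minimal then $h^\circ=h$, and $\W(f)$ is called the \emph{total curvature}, or total scalar curvature. This paper answers the following question: what is the least total curvature of a complete minimal submanifold which is not a plane?
\medskip

For surfaces the answer is classical. By the work of Osserman \cite{Oss} and Chern--Osserman \cite{CO}, a finite value of $\int|h|^2$ is a multiple of $4\pi$. In $\R^3$ it is a multiple of $8\pi$, and the value $8\pi$ belongs to the catenoid and to Enneper's surface. These facts rest on the holomorphicity of the Gauss map, which has no counterpart in higher dimensions.

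For $n\geq3$, Anderson \cite{And} proved that a complete minimal submanifold of finite total curvature has finitely many ends, and that it is a plane if it has only one; see also Shen--Zhu \cite{SZ}. It is also a plane if its total curvature is small enough. This \emph{gap theorem} has been proved in several forms, among others by B\'erard \cite{Ber}, Ni \cite{Ni}, Yun \cite{Yun}, Xu--Gu \cite{XG} and Seo \cite{Seo}. These proofs combine the identity of Simons, or that of Bochner, with the Sobolev inequality on submanifolds, and the thresholds they give are expressed through the Sobolev constant. To our knowledge the best threshold had not been found in any dimension $n\geq3$, even for hypersurfaces. Sharp lower bounds for $\W$ are in general scarce when $n\geq3$; a recent one, for flat tori, is due to Ni--Wang--Xie \cite{NWX}.
\medskip

Our starting point is the argument by which Mondino and Nguyen \cite[Section 5]{MN} show that round spheres minimize their generalized Willmore energies. They compare $\det h$, the Jacobian of the Gauss map, with a pointwise conformal invariant built from $h^\circ$. They then bound the integral of the Jacobian from below by moving a hyperplane until it first touches the hypersurface. We use the contacts of saddle type in place of the first contact. At a saddle $|h^\circ|^n$ alone dominates the determinant, and this bound survives the addition of any multiple of $g$ to $h$. Hyperplanes can therefore be replaced by spheres at no cost, which is what makes the argument work on a noncompact submanifold.

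For \emph{closed} submanifolds, the counting of contacts is the method of Chern--Lashof \cite{CL}. It was used to bound the Willmore energy below by Betti numbers by Pinkall \cite{Pin} and by Shiohama--Xu \cite{SX}. For noncompact submanifolds the Chern--Lashof inequalities are false in general; substitutes, under hypotheses on the behaviour at infinity, are studied in \cite{Win,vG,DK}. We prove that for a proper immersion of finite Willmore energy the inequalities hold unchanged in degrees $1,\dots,n-1$ (see Proposition \ref{prop:CL}).
\medskip

Write $\omega_n$ for the volume of the unit sphere $S^n$. Our main result is that a complete minimal submanifold of dimension $n\geq3$ with $e$ ends satisfies
\begin{equation}\label{eq:Cn}
\int_M|h|^n\,d\mu_g\geq(e-1)\,\Cat_n,\qquad \Cat_n:=n^{\frac n2}(n-1)^{\frac n2-1}\omega_n .
\end{equation}
The number $\Cat_n$ is the total curvature of the $n$-dimensional catenoid. It is the best constant in the gap theorem, in every codimension, and the catenoid is the only extremal (see Theorem \ref{thm:main}). It is also the exact threshold for the curvature estimate for minimal submanifolds of Riemannian manifolds (see Corollary \ref{cor:reg}).

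If minimality is dropped, a proper immersion with $e$ ends still satisfies
\begin{equation}\label{eq:Ln}
\W(f)\geq(e-1)\,\Lambda_n,\qquad \Lambda_n:=n^{\frac n2}(n-1)^{1-\frac n2}\omega_n .
\end{equation}
This is sharp too, and the extremal is a rotational hypersurface different from the catenoid (see Theorem \ref{thm:proper}).

In the last Section \ref{sec:LY} we apply these results to closed submanifolds, by means of conformal invariance. We obtain a higher dimensional form of the inequality of Li and Yau \cite{LY} which is optimal for every multiplicity (see Theorem \ref{thm:LY} and Proposition \ref{prop:sharp}). We also show that the analogous statement for $\int|H|^n$ is false in high dimensions (see Proposition \ref{prop:H}).

\section{Background Material}

\subsection{Submanifold Geometry}
Throughout, $M$ is a connected manifold without boundary, of dimension $n\geq3$, and $f:M\to\R^N$ is a smooth immersion, $N>n$. Norms of tensors are Hilbert--Schmidt norms. If the ambient metric is multiplied by $e^{2\phi}$, then $h$ changes by a normal vector times $g$, and
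\begin{equation}\label{eq:conf}
|\hat h^\circ|=e^{-\phi}|h^\circ|,\qquad d\mu_{\hat g}=e^{n\phi}d\mu_g .
\end{equation}
This is the conformal invariance of $\W$.

Let $UM$ be the unit normal bundle. It carries the measure $d\xi\,d\mu_g$, where $d\xi$ is the standard measure on the fibre $S^{N-n-1}$ (the counting measure if $N=n+1$). For a normal vector $\xi$ we put $h_\xi:=\langle h,\xi\rangle$, and we identify this form with its matrix in an orthonormal basis.

For a symmetric $n\times n$ matrix $S$, let $D_k(S):=|\det S|$ if $S$ has exactly $k$ negative eigenvalues, and $D_k(S):=0$ otherwise. The function $D_k$ is continuous and $D_k(-S)=D_{n-k}(S)$. The \emph{total absolute curvature of index $k$} is
\[
\tau_k:=\frac1{\omega_{N-1}}\int_{UM}D_k(h_\xi)\,d\xi\,d\mu_g .
\]
Replacing $\xi$ by $-\xi$ gives
\begin{equation}\label{eq:sym}
\tau_k=\tau_{n-k}.
\end{equation}

We write $b_k=b_k(M)$ for the dimension of $H_k(M;\Z_2)$, which may be infinite. If $M$ has $e$ ends, then
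\begin{equation}\label{eq:ends}
b_{n-1}\geq e-1 .
\end{equation}
Indeed, suppose that the complement of a smooth compact domain has unbounded components $V_0,\dots,V_m$. For $1\leq i,j\leq m$, a proper line running from infinity in $V_0$ to infinity in $V_i$ has intersection number $\delta_{ij}$ modulo $2$ with the cycle $\partial V_j$. Hence $\partial V_1,\dots,\partial V_m$ are independent in homology.

\subsection{Rotational Necks}
Consider a rotational hypersurface of $\R^n\times\R$ whose profile $(r(s),z(s))$ satisfies $r'=\sin\varphi$, $z'=\cos\varphi$. Its principal curvatures are $\lambda=\cos\varphi/r$, with multiplicity $n-1$, and $-\varphi'$. Given $\sigma>0$, they have the form
\begin{equation}\label{eq:eig}
(\lambda,\dots,\lambda,-\sigma\lambda),\qquad\lambda\neq0,
\end{equation}
exactly when $\varphi'=\sigma\cos\varphi/r\neq0$. In this case $r^\sigma\cos\varphi$ is constant, and the hypersurface is, up to a similarity, an open subset of
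\[
\Neck_\sigma:=\big\{(x,z):|x|\geq1,\ |z|=w_\sigma(|x|)\big\},\qquad
w_\sigma(r):=\int_1^r\frac{dt}{\sqrt{t^{2\sigma}-1}} .
\]
The \emph{neck} $\Neck_\sigma$ is properly embedded, real analytic and diffeomorphic to $\R\times S^{n-1}$, and on it $\lambda=r^{-1-\sigma}$. Its Gauss map is a diffeomorphism onto $S^n$ minus two points, so $\int\sigma\lambda^n\,d\mu_g=\omega_n$. As $|h^\circ|^2=\frac{n-1}n(1+\sigma)^2\lambda^2$, we find
\[
\W(\Neck_\sigma)=\Big(\frac{n-1}n\Big)^{\frac n2}\frac{(1+\sigma)^n}{\sigma}\,\omega_n .
\]
The \emph{catenoid} is $\Neck_{n-1}$. The constants in \eqref{eq:Cn} and \eqref{eq:Ln} are
\begin{equation}\label{eq:values}
\Cat_n=\W(\Neck_{n-1}),\qquad\Lambda_n=\W(\Neck_{1/(n-1)}).
\end{equation}
By a \emph{copy} of $\Neck_\sigma$ we mean the image of $\Neck_\sigma\subset\R^{n+1}\subset\R^N$ under a similarity of $\R^N$.

We will use a theorem of do Carmo and Dajczer \cite[Theorem 4.2]{dCD}: a hypersurface of $\R^{n+1}$, $n\geq3$, whose principal curvatures are $\lambda\neq0$, with multiplicity $n-1$, and a function of $\lambda$ different from $\lambda$, is locally contained in a rotational hypersurface.

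\begin{lemma}\label{lem:neck}
Let $f$ be proper, with $h^\circ\not\equiv0$, and let $\sigma>0$. Assume that at each point where $h^\circ\neq0$ we have $h=A\otimes\nu$, where $\nu$ is a unit normal and $A$ has eigenvalues of the form \eqref{eq:eig}. Then $f$ is an embedding onto a copy of $\Neck_\sigma$.
\end{lemma}

\begin{proof}
Let $V$ be a component of the open set $\{h^\circ\neq0\}$. Locally on $V$ we can choose $\nu$ smooth. The part of the Codazzi equation orthogonal to $\nu$ is
\[
A(Y,Z)\nabla^\perp_X\nu=A(X,Z)\nabla^\perp_Y\nu .
\]
Taking for $X$ and $Y=Z$ two orthonormal eigenvectors of $A$, we get $\nabla^\perp\nu=0$. So the space $df(TM)\oplus\R\nu$ is locally constant, and $f|_V$ is locally a hypersurface of an affine $(n+1)$-plane. By the theorem just quoted and the description of the profile, each point of $V$ has a neighbourhood which is mapped into a copy of $\Neck_\sigma$.

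Two copies sharing an open piece coincide, by analyticity. Hence $f(V)$ lies in a single copy $\Neck$. Now $\Neck$ is a closed set and has no umbilical points, so $h^\circ\neq0$ on the closure of $V$. Therefore $V=M$. The map $f:M\to\Neck$ is then a proper local diffeomorphism, hence a covering, and $\Neck$ is simply connected because $n\geq3$.
\end{proof}

\subsection{Two Pointwise Inequalities}
For $1\leq k\leq n-1$ set
\[
a_k:=\Big(\frac{n-k}k\Big)^{\frac n2-k},\qquad\text{so that}\qquad a_1=a_{n-1}=(n-1)^{\frac n2-1}.
\]
Part i) of the next lemma is the inequality used by Pinkall \cite{Pin}. Part ii) is its counterpart for traceless matrices.

\begin{lemma}\label{lem:alg}
Let $S$ be a symmetric $n\times n$ matrix with traceless part $S^\circ$, and let $1\leq k\leq n-1$.

i) We have $n^{n/2}a_k^{-1}D_k(S)\leq|S^\circ|^n$.

ii) If $\tr S=0$, then $n^{n/2}a_kD_k(S)\leq|S^\circ|^n$.

\noindent If $k\in\{1,n-1\}$, $S^\circ\neq0$ and equality holds, then the eigenvalues of $S$ have the form \eqref{eq:eig}, with $\sigma=1/(n-1)$ in case i) and $\sigma=n-1$ in case ii).
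\end{lemma}

\begin{proof}
We may assume $D_k(S)>0$. Put $l=n-k$. Let $-\alpha$ be the mean of the $k$ negative eigenvalues and $\beta$ the mean of the $l$ positive ones. The inequality of arithmetic and geometric means and the Cauchy--Schwarz inequality, applied within each group, give
\[
|\det S|\leq\alpha^k\beta^l,\qquad
|S^\circ|^2\geq k\alpha^2+l\beta^2-\frac{(l\beta-k\alpha)^2}n=\frac{kl}n(\alpha+\beta)^2 .
\]
Equality holds only if the eigenvalues in each group coincide. With $u=\alpha/(\alpha+\beta)$ we obtain
\[
|\det S|\leq\Big(\frac n{kl}\Big)^{\frac n2}u^k(1-u)^l\,|S^\circ|^n .
\]
The coefficient on the right has its only maximum on $[0,1]$ at $u=k/n$, where it equals $n^{-n/2}a_k$. If $\tr S=0$, then $u=l/n$ and the coefficient equals $n^{-n/2}a_k^{-1}$. This proves both inequalities. Equality requires $\alpha/\beta=k/l$ in case i) and $\alpha/\beta=l/k$ in case ii), which gives the last claim.
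\end{proof}

The second lemma is the reason why the codimension does not affect the constants.

\begin{lemma}\label{lem:avg}
At every point $x\in M$,
\[
\frac1{\omega_{N-1}}\int_{U_xM}|h^\circ_\xi|^n\,d\xi\leq\frac2{\omega_n}|h^\circ|^n .
\]
Equality holds only if the normal vectors $h^\circ_{ij}$ lie on one line.
\end{lemma}

\begin{proof}
For a unit normal vector $\nu$ we have the standard integral
\[
\int_{U_xM}|\langle\nu,\xi\rangle|^n\,d\xi
=\frac{2\pi^{\frac{N-n-1}2}\,\Gamma(\frac{n+1}2)}{\Gamma(\frac N2)}=\frac{2\omega_{N-1}}{\omega_n}.
\]
The claim follows from the triangle inequality in $L^{n/2}(U_xM)$, applied to the sum $|h^\circ_\xi|^2=\sum_{i,j}\langle h^\circ_{ij},\xi\rangle^2$. Since $n/2>1$, equality forces the nonzero summands to be proportional.
\end{proof}

\section{Willmore Energy of Noncompact Submanifolds}

On a closed submanifold, $\tau_k$ is the average number of critical points of index $k$ of a height function, and so $\tau_k\geq b_k$. On a noncompact one the critical points may be lost at infinity. For example, the cylinder $\R\times S^{n-1}$ has $b_{n-1}=1$ and $\tau_{n-1}=0$. We first show that such a loss requires infinite Willmore energy.

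\subsection{The Chern--Lashof Inequalities}

\begin{proposition}\label{prop:CL}
Let $f:M^n\to\R^N$ be a proper immersion with $\W(f)<\infty$. Then
\[
\tau_k\geq\max\{b_k,b_{n-k}\}\qquad\text{for }1\leq k\leq n-1 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:sym} it is enough to prove $\tau_k\geq b_k$. For $t\in\R$ define
\[
I(t):=\int_{UM}D_k(h_\xi+tg)\,d\xi\,d\mu_g .
\]
The traceless part of $h_\xi+tg$ is $h^\circ_\xi$ for every $t$. By Lemma \ref{lem:alg} i), the integrand is therefore bounded by a constant times $|h^\circ|^n$, uniformly in $t$. Since $\W(f)<\infty$ and $D_k$ is continuous, dominated convergence shows that $I$ is bounded and continuous. Note that $I(0)=\omega_{N-1}\tau_k$.

Consider the map
\[
E:UM\times(0,\infty)\to\R^N,\qquad E(x,\xi,r):=f(x)-r\xi .
\]
The absolute value of its Jacobian is
\begin{equation}\label{eq:jac}
r^{N-n-1}|\det(g+rh_\xi)|=r^{N-1}|\det(h_\xi+r^{-1}g)| .
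\end{equation}
For $p\notin f(M)$ let $L_p:=\frac12|f-p|^2$. A point $x$ is critical for $L_p$ if and only if $p=E(x,\xi,r)$ for some $\xi$ and $r$, which are then unique. The Hessian of $L_p$ at such a point is $g+rh_\xi$. By Sard's theorem, $L_p$ is a Morse function for almost every $p$. Its sublevel sets are compact because $f$ is proper.

Let $b\leq b_k$ be a nonnegative integer. Choose $d$ so large that $K:=\{|f|\leq d\}$ contains cycles representing $b$ independent classes of $H_k(M;\Z_2)$. Let $R>d$, and let $p\notin f(M)$ be such that $|p|<R-d$ and $L_p$ is a Morse function. There is a regular value $c<R^2/2$ with $K\subset\{L_p\leq c\}$. The chosen cycles are independent in the homology of this sublevel set, since they are independent in that of $M$. By the Morse inequalities \cite[Sections 3 and 5]{Mil}, $L_p$ has at least $b$ critical points of index $k$ with $|f-p|<R$.

Apply the area formula to $E$ on the set where $r<R$ and $g+rh_\xi$ is nondegenerate of index $k$. By \eqref{eq:jac} and the previous paragraph,
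\[
b\,\frac{\omega_{N-1}}N(R-d)^N\leq\int_0^Rr^{N-1}I(1/r)\,dr .
\]
We divide by $R^N/N$ and let $R\to\infty$. The right hand side tends to $I(0)$, and so $b\leq\tau_k$.
\end{proof}

\subsection{The Sharp Lower Bounds}

\begin{theorem}\label{thm:proper}
Let $f:M^n\to\R^N$ be a proper immersion of a connected manifold, $n\geq3$, and put $\beta_k:=\max\{b_k,b_{n-k}\}$.

i) We have
\[
\W(f)\geq\frac{n^{n/2}\omega_n}2\sum_{k=1}^{n-1}a_k^{-1}\beta_k\geq\Lambda_n\,b_{n-1}.
\]
If $0<\W(f)<\infty$, then $\W(f)=\Lambda_nb_{n-1}$ if and only if $f$ is an embedding onto a copy of $\Neck_{1/(n-1)}$.

ii) If $f$ is minimal, then
\[
\W(f)\geq\frac{n^{n/2}\omega_n}2\sum_{k=1}^{n-1}a_k\,\beta_k\geq\Cat_n\,b_{n-1}.
\]
If moreover $0<\W(f)<\infty$, then $\W(f)=\Cat_nb_{n-1}$ if and only if $f$ is an embedding onto a catenoid.
\end{theorem}

\begin{remark}
Together with \eqref{eq:ends}, part i) gives \eqref{eq:Ln}. In particular, up to similarities, $\Neck_{1/(n-1)}$ is the unique minimizer of the Willmore energy among proper immersions with at least two ends, in any codimension.
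\end{remark}

\begin{proof}
We may assume $\W(f)<\infty$. Put $c_k=n^{n/2}a_k^{-1}$ and $\sigma=1/(n-1)$ in case i), and $c_k=n^{n/2}a_k$ and $\sigma=n-1$ in case ii). For each $\xi$, at most one of the numbers $D_k(h_\xi)$ is nonzero. Proposition \ref{prop:CL}, Lemma \ref{lem:alg} and Lemma \ref{lem:avg}, in this order, give
\begin{equation}\label{eq:chain}
\sum_{k=1}^{n-1}c_k\beta_k\leq\sum_{k=1}^{n-1}c_k\tau_k
\leq\frac1{\omega_{N-1}}\int_{UM}|h^\circ_\xi|^n\,d\xi\,d\mu_g\leq\frac2{\omega_n}\W(f).
\end{equation}
Since $n\geq3$, the indices $1$ and $n-1$ are distinct, and the first sum is at least $2c_1b_{n-1}$. Moreover $c_1\omega_n$ equals $\Lambda_n$ in case i) and $\Cat_n$ in case ii). This proves the inequalities. The necks give equality by \eqref{eq:values}.

Conversely, assume $0<\W(f)=c_1\omega_nb_{n-1}<\infty$. Then \eqref{eq:chain} is a chain of equalities even when only the terms $k=1$ and $k=n-1$ are kept. All integrands are continuous, so equality holds in Lemma \ref{lem:avg} at every point, and
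\begin{equation}\label{eq:equal}
c_1\big(D_1(h_\xi)+D_{n-1}(h_\xi)\big)=|h^\circ_\xi|^n\qquad\text{on all of }UM .
\end{equation}
Fix a point where $h^\circ\neq0$. By Lemma \ref{lem:avg}, $h^\circ=S\otimes\nu$ for a unit normal $\nu$ and a matrix $S\neq0$. If $\langle\xi,\nu\rangle\neq0$, then $h^\circ_\xi\neq0$, and by \eqref{eq:equal} and Lemma \ref{lem:alg} the eigenvalues of $h_\xi$ have the form \eqref{eq:eig}. In particular they are of both signs, so that
\[
|\langle H,\xi\rangle|\leq|h^\circ_\xi|=|S|\,|\langle\nu,\xi\rangle| .
\]
By continuity this holds for every $\xi$, and hence $H$ is a multiple of $\nu$. Thus $h=h_\nu\otimes\nu$, where $h_\nu$ has eigenvalues of the form \eqref{eq:eig}. Lemma \ref{lem:neck} concludes the proof.
\end{proof}

\section{Total Curvature of Minimal Submanifolds}

To pass from Theorem \ref{thm:proper} to the gap theorem, we need to know that a nonflat example is proper and has more than one end. This is due to Anderson \cite{And}. Since that paper is a preprint, we include a proof.

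\begin{lemma}\label{lem:And}
Let $f:M^n\to\R^N$, $n\geq3$, be a complete minimal immersion with $\W(f)<\infty$. Then $f$ is proper and $M$ has a finite number $e\geq1$ of ends. If $e=1$, then $f$ is an embedding onto an affine $n$-plane.
\end{lemma}

\begin{proof}
The manifold $M$ is noncompact, as $f$ is harmonic. Fix $o\in M$, assume $f(o)=0$, and let $\rho$ be the intrinsic distance from $o$. We first claim that
\begin{equation}\label{eq:decay}
\rho\,|h|\to0\qquad\text{as }\rho\to\infty .
\end{equation}
Otherwise there are $\eta>0$ and points $q_j$ with $\rho_j:=\rho(q_j)\to\infty$ and $\rho_j|h|(q_j)\geq4\eta$. Let $x_j$ maximize $(\rho_j/2-d(x,q_j))|h|(x)$ over the closed ball of radius $\rho_j/2$ about $q_j$. After rescaling so that $|h|(x_j)=1$, we have $|h|\leq2$ on the ball $B_j$ of radius $\eta$ about $x_j$. Near $x_j$ the immersion is then a graph over a disc of fixed size, bounded in $C^2$, and interior estimates for the minimal surface system bound $\nabla h$. Hence $\int_{B_j}|h|^n\geq c>0$. This integral is scale invariant and the balls $B_j$ leave every compact set, which contradicts $\W(f)<\infty$.

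Along a minimizing geodesic from $o$, parametrized by arclength $s$, we have $|f|\leq s$ and
\[
\frac d{ds}\langle f,f'\rangle=1+\langle f,f''\rangle\geq1-s|h| .
\]
By \eqref{eq:decay}, the tangential part $f^\top$ of the position vector satisfies
\[
(1-o(1))\rho\leq|f^\top|\leq|f|\leq\rho\qquad\text{as }\rho\to\infty .
\]
So $f$ is proper and $|f|$ has no critical points outside a compact set. It follows that $M$ has finitely many ends, and that for large $r$ the closed hypersurface $\Gamma_r:=\{|f|=r\}$ has one component for each end.

The second fundamental form of $\Gamma_r$ in $M$ is $(g+\langle h,f\rangle)/|f^\top|=r^{-1}(g+o(1))$, and the sectional curvatures of $M$ along $\Gamma_r$ are $o(r^{-2})$. By the Gauss equation, those of $\Gamma_r$ are $(1+o(1))r^{-2}$. Since $n-1\geq2$, Bishop's comparison theorem bounds the volume of each component of $\Gamma_r$ by $(1+o(1))\omega_{n-1}r^{n-1}$. From $\Delta|f|^2=2n$ we then get
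\[
n\,\mu_g(\{|f|\leq r\})=\int_{\Gamma_r}|f^\top|\leq(e+o(1))\,\omega_{n-1}r^n .
\]
By the monotonicity formula \cite[Section 17]{Sim}, the ratio $n\mu_g(\{|f|\leq r\})/(\omega_{n-1}r^n)$ is nondecreasing and at least $1$, and it is constant only if $f$ is everywhere tangent to $M$. If $e=1$ the ratio is constant. A neighbourhood of $o$ is then a cone which is smooth at its vertex, so it is flat. By analyticity $h\equiv0$, and the claim follows from completeness.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $f:M^n\to\R^N$ be a complete minimal immersion of a connected manifold, with $n\geq3$ and $N>n$ arbitrary. If $f(M)$ is not an affine $n$-plane, then
\[
\int_M|h|^n\,d\mu_g\geq\Cat_n=n^{\frac n2}(n-1)^{\frac n2-1}\omega_n ,
\]
with equality if and only if $f$ is an embedding onto a catenoid in an affine $(n+1)$-plane.

More generally, if the total curvature is finite and $M$ has $e$ ends, then
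\[
\int_M|h|^n\,d\mu_g\geq(e-1)\,\Cat_n ,
\]
with equality only for planes and catenoids.
\end{theorem}

\begin{proof}
We may assume $0<\W(f)<\infty$. By Lemma \ref{lem:And}, $f$ is proper and $e\geq2$. Theorem \ref{thm:proper} ii) and \eqref{eq:ends} give
\[
\W(f)\geq\Cat_nb_{n-1}\geq(e-1)\,\Cat_n\geq\Cat_n .
\]
If $\W(f)$ equals either of the last two terms, then $\W(f)=\Cat_nb_{n-1}$, and $f$ is an embedding onto a catenoid by the same theorem. The converse is \eqref{eq:values}.
\end{proof}

\begin{remark}
The restriction $n\geq3$ is necessary: the complex curve $z\mapsto(z,z^2)$ has half the total curvature of the two-dimensional catenoid.

In codimension one there is a second gap. Here the ends are regular at infinity when the total curvature is finite \cite{And}, and Schoen \cite{Sch} proved that a connected complete minimal hypersurface with exactly two such ends is a catenoid. So every complete minimal hypersurface other than the plane and the catenoid has total curvature greater than $2\,\Cat_n$.
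\end{remark}

The usual blow-up argument turns Theorem \ref{thm:main} into a curvature estimate with the optimal threshold.

\begin{corollary}\label{cor:reg}
Let $X$ be a closed Riemannian manifold, $n\geq3$ and $E<\Cat_n$. There is $C=C(X,n,E)$ with the following property. If $M^n\to X$ is a minimal immersion and $B_r(p)$, $r\leq1$, is a relatively compact intrinsic ball with $\int_{B_r(p)}|h|^n\,d\mu_g\leq E$, then $|h|(p)\leq C/r$. For $E=\Cat_n$ this fails when $X$ is a flat torus of dimension $n+1$.
\end{corollary}

\begin{proof}
Suppose that $r_j|h|(p_j)\to\infty$ along a sequence of such balls. Let $x_j$ maximize $(r_j-d(x,p_j))|h|(x)$ over the $j$-th ball, and rescale so that $|h|(x_j)=1$. Then $|h|\leq2$ on intrinsic balls about $x_j$ whose radii tend to infinity, and the rescaled ambient metrics converge smoothly to the Euclidean one. By interior elliptic estimates, a subsequence converges smoothly, as pointed immersions, to a complete connected minimal immersion into Euclidean space. The limit has $|h|=1$ at the base point and total curvature at most $E$. This contradicts Theorem \ref{thm:main}. For the last claim, project smaller and smaller catenoids to the torus.
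\end{proof}

\section{Li--Yau Inequalities in Higher Dimensions}\label{sec:LY}

We end with closed submanifolds. Li and Yau \cite{LY} proved that a closed surface which passes $\theta$ times through some point satisfies $\int|H|^2\geq4\pi\theta$. By the Gauss--Bonnet theorem, for a connected surface this is equivalent to
\[
\int_M|h^\circ|^2\,d\mu_g\geq8\pi(\theta-1)+4\pi b_1 .
\]
For $n\geq3$ the integrals of $|H|^n$ and of $|h^\circ|^n$ are no longer tied by such an identity, and only the second is conformally invariant. Three questions arise.

1) How much Willmore energy does a point of multiplicity $\theta$ force?

2) Is the resulting bound optimal for every $\theta$?

3) Chen's inequality \cite{Chen} states that $\int|H|^n\geq\omega_n$. Does a point of multiplicity $\theta$ improve it to $\int|H|^n\geq\theta\omega_n$?
\medskip

As for surfaces, an inversion turns the sheets through a point into ends. This answers the first question.

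\begin{theorem}\label{thm:LY}
Let $f:M^n\to\R^N$ be an immersion of a closed connected manifold, $n\geq3$, and let $y\in f(M)$ have $\theta$ preimages. Then
\begin{equation}\label{eq:LY}
\W(f)\geq\Lambda_n\big(\theta-1+b_1(M)\big),
\end{equation}
with equality only if $f$ is an embedding onto a round sphere. In particular, $f$ is an embedding whenever $\W(f)\leq\Lambda_n(1+b_1(M))$.
\end{theorem}

\begin{proof}
The manifold $M':=M\setminus f^{-1}(y)$ is connected, and $\tilde f:=(f-y)/|f-y|^2$ is a proper immersion of $M'$. By \eqref{eq:conf}, $\W(\tilde f)=\W(f)$. With $\Z_2$ coefficients, the exact sequence of the pair $(M,M')$ reads
\[
0\to H_n(M)\to\Z_2^{\,\theta}\to H_{n-1}(M')\to H_{n-1}(M)\to0 .
\]
By Poincar\'e duality, $b_{n-1}(M')=\theta-1+b_1(M)$. Theorem \ref{thm:proper} i) gives \eqref{eq:LY}.

Suppose that equality holds and $\W(f)>0$. Then $\tilde f$ is an embedding onto a copy of $\Neck_\sigma$ with $\sigma=1/(n-1)<1$, so $|\tilde h^\circ|$ is comparable to $|\tilde f|^{-1-\sigma}$ at infinity. But \eqref{eq:conf} gives $|\tilde h^\circ|=|f-y|^2|h^\circ|=O(|\tilde f|^{-2})$, a contradiction. So equality forces $h^\circ\equiv0$, and then $f$ is an embedding onto a round sphere.
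\end{proof}

For $\theta=1$, inequality \eqref{eq:LY} is contained in Pinkall's theorem \cite{Pin}. The next proposition answers the second question.

\begin{proposition}\label{prop:sharp}
Let $n\geq3$, $\theta\geq2$, $b\geq0$ and $\varepsilon>0$. Let $M$ be the connected sum of $S^n$ with $b$ copies of $S^1\times S^{n-1}$. There is an immersion $f:M\to\R^{n+1}$ having a point with $\theta$ preimages and satisfying
\[
\W(f)\leq(\Lambda_n+\varepsilon)(\theta-1+b).
\]
\end{proposition}

\begin{proof}
Let $\sigma=1/(n-1)$ and $w=w_\sigma$. As $r\to\infty$ we have
\[
r^{-1}|w|+|w'|+r|w''|=O(r^{-\sigma}).
\]
Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In the definition of $\Neck_\sigma$, replace the two graphs $z=\pm w(r)$ by $z=\pm\chi(r/R)w(r)$. Over $R\leq r\leq2R$ the new graphs have $|h|=O(R^{-1-\sigma})$, and so energy $O(R^{-n\sigma})$. For $R$ large we obtain an immersion of $\R\times S^{n-1}$ with energy at most $\Lambda_n+\varepsilon$. Both of its ends coincide with the hyperplane $\{z=0\}$ outside a ball.

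Take $\theta$ superimposed sheets, each equal to $\{z=0\}$, and $\theta-1+b$ disjoint balls of radius $3R$ in this hyperplane. Over each ball, replace two of the sheets by a translate of the modified neck. We use $\theta-1$ balls to join each sheet to the next one, and the other $b$ balls to join the first sheet to the second. The energy of the result is at most $(\Lambda_n+\varepsilon)(\theta-1+b)$.

Finally, invert about a point which lies neither on this hypersurface nor on $\{z=0\}$. Each of the $\theta$ flat ends becomes a punctured spherical cap, and closes up smoothly at the centre of the inversion. This gives the required immersion of $M$.
\end{proof}

\begin{remark}
Guo, Li and Wang \cite{GLW} conjectured that suitable products of round spheres minimize $\W$ among hypersurfaces of their topological type. For $S^1\times S^{n-1}$ their candidate is $S^1(\sqrt{(n-1)/n})\times S^{n-1}(\sqrt{1/n})\subset S^{n+1}$, whose energy is $2\pi\sqrt{n-1}\,\omega_{n-1}$. Wallis' inequality $\omega_n\geq\sqrt{2\pi/n}\;\omega_{n-1}$ gives, for $n\geq3$,
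\[
2\Lambda_n\geq2\sqrt{2\pi}\Big(\frac n{n-1}\Big)^{\frac{n-1}2}\sqrt{n-1}\,\omega_{n-1}>2\pi\sqrt{n-1}\,\omega_{n-1}.
\]
By Theorem \ref{thm:LY}, every immersion of $S^1\times S^{n-1}$ with a double point, in any codimension, has more energy than the candidate. We make no claim about the conjecture for embeddings.
\end{remark}

The answer to the third question is negative in high dimensions.

\begin{proposition}\label{prop:H}
Let $\theta\geq2$ and $\varepsilon>0$. For all sufficiently large $n$ there is an immersion $S^n\to\R^{n+1}$ having a point with at least $\theta$ preimages and satisfying $\int|H|^n\,d\mu_g<(1+\varepsilon)\omega_n$.
\end{proposition}

\begin{proof}
Fix a smooth family of immersed curves $\gamma_t:\R\to\R^2$, $t\geq0$, with the following properties: $\gamma_t(s)=(s,0)$ if $|s|\geq1$ or $t\geq1$; $\gamma_t=\gamma_0$ for $t\leq\frac12$; and $\gamma_0$ passes at least $\theta$ times through one point. Such a family is obtained by folding a line into parallel strands and then pushing the strands together. Below, $C$ denotes constants which depend only on this family.

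For $0<\delta\leq1$ consider
\[
F:\R^{n-1}\times\R\to\R^{n-1}\times\R^2,\qquad F(x,s):=\big(x,\delta\gamma_{|x|}(s)\big).
\]
This is an immersion which parametrizes a hyperplane outside $Q:=\{|x|\leq1,\ |s|\leq1\}$. It is obtained by rotating the surface $(t,\delta\gamma_t(s))$ of $\R^3$. Two of its principal curvatures are those of this surface, and they are bounded by $C/\delta$. The other $n-2$ equal $-\nu_0/t$, where $\nu_0$ is the $t$-component of the unit normal of the surface. We have $|\nu_0|\leq C\delta$, and $\nu_0=0$ for $t\leq\frac12$. Hence $n|H|\leq C/\delta+Cn\delta$, and the choice $\delta=n^{-1/2}$ gives $|H|\leq Cn^{-1/2}$.

The volume of $Q$ in the induced metric is at most $C\omega_{n-2}$, and $\omega_{n-2}=\frac{n-1}{2\pi}\omega_n$. Therefore, for large $n$,
\[
\int|H|^n\,d\mu_g\leq Cn\Big(\frac C{\sqrt n}\Big)^n\omega_n<\frac\varepsilon2\,\omega_n .
\]
For such an $n$, flatten the unit sphere in a small neighbourhood of a point, by cutting off its graph over the tangent plane. The curvature stays bounded as the neighbourhood shrinks, so we can do this while increasing $\int|H|^n$ by less than $\varepsilon\omega_n/2$. Since the integral is scale invariant, inserting a small copy of $F$ in the flat part completes the construction.
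\end{proof}

\end{document}
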